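\documentclass{amsbook}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\NM}{\overline{\operatorname{NM}}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pt}{\mathrm{pt}}
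\newcommand{\vir}{\mathrm{vir}}
\newcommand{\bb}{\mathbf{b}}

\begin{document}

\title{Quantum cohomology and Mori fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the genus zero Gromov-Witten invariants of a smooth
projective variety determine the time at which its minimal model
program with scaling ends, however singular the intermediate models
are. This time is therefore a symplectic invariant. It is the
valuation of an eigenvalue of quantum multiplication by $c_1$ whenever
that operator converges, in particular for every Fano manifold. For
runnings by smooth blow-downs and simple git flips we show, with no
convergence assumption, that the valuations up to this time are
exactly the transition times, as predicted by Charest and Woodward.
\end{abstract}

\tableofcontents

\chapter{Introduction}

Gromov-Witten theory and the minimal model program (mmp) are both
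built from rational curves, and since the work of Ruan
\cite{ruan:rays} one has asked how much of the second is visible in
the first. Koll\'ar \cite{kollar:low} and Ruan \cite{ruan:vir} showed
that the invariants detect uniruledness, that is, \emph{whether} the
program ends in a Mori fibration. Charest-Woodward \cite{cw} proposed
a quantitative answer, as the closed string part of a conjectural
decomposition of the Fukaya category. Shrink the symplectic class in
the direction of the canonical class, and record the times at which
the variety undergoes a transition. These times should be the
valuations of the eigenvalues of quantum multiplication by the first
Chern class. Here we show that the invariants always detect
\emph{when} the program ends, and we prove the prediction for a large
class of singularity-free runnings.

We need some notation. Let $X$ be a smooth complex projective variety
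of dimension $n$ with canonical class $K=-c_1$, and let
$\omega\in N^1(X)$ be an ample real divisor class. A running of the
mmp with scaling follows the path $\omega+tK$. It performs a
divisorial contraction or a flip each time the path leaves the ample
cone of the current model. The \emph{extinction time} is
\[
\tau=\sup\{t\ge 0 \mid \omega+tK \text{ is pseudo-effective}\}\in(0,\infty].
\]
It is finite exactly when $X$ is uniruled \cite{bdpp}, and in that
case the running ends with a Mori fibration at time $\tau$. The number
$1/\tau$ is the Fujita invariant of $(X,\omega)$. The intermediate
models are singular in general, and have no Gromov-Witten theory.

For $\beta\in H_2(X,\Z)$ with $c_1(\beta)\ge 2$ let
\[
G_\beta=\langle \psi^{c_1(\beta)-2}\,\pt\rangle_{0,1,\beta}
\]
be the coefficient of the \emph{quantum period}, and put $G_\beta=0$
for other classes. A non-constant map $f:\P^1\to X$ is \emph{free} if
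$f^*TX$ is globally generated. The main result is the following.

\begin{theorem}\label{main}
Let $X$ be any smooth projective variety and $\omega$ an ample class.
\begin{enumerate}
\item {\rm (Vanishing)} If $\omega(\beta)<\tau c_1(\beta)$ then $G_\beta=0$.
\item {\rm (Positivity)} If $\omega(\beta)=\tau c_1(\beta)$ then
$G_\beta\ge 0$, and $G_\beta>0$ if and only if $\beta$ is the class of
a free curve.
\item {\rm (Extinction time)} With the convention $\min\emptyset=\infty$,
\[
\tau=\min\{\,\omega(\beta)/c_1(\beta)\mid G_\beta\neq 0\,\}.
\]
\end{enumerate}
\end{theorem}

No positivity is assumed of $c_1$. The moduli spaces involved may
contain spheres of arbitrarily negative Chern number, and $G_\beta$
can be non-zero for classes that are not movable (Example
\ref{hirz}).

\begin{corollary}\label{invariance}
Let $(X,\omega)$ and $(X',\omega')$ be smooth projective varieties
with ample classes. Let $\varphi:X\to X'$ be a diffeomorphism that
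identifies $\omega$ with $\omega'$ and identifies the symplectic
deformation classes of the K\"ahler forms, for example a
symplectomorphism. Then the two extinction times agree, and
$\varphi_*$ identifies the classes of free curves with
$\omega(\beta)=\tau c_1(\beta)$. In particular the Fujita invariant is
a symplectic invariant.
\end{corollary}

We turn to eigenvalues. Let $\Lambda$ be the universal Novikov field
of series $\sum a_iq^{e_i}$ with $a_i\in\C$ and real $e_i\to\infty$.
It is algebraically closed. Write $\val$ for the least exponent, with
$\val(0)=\infty$. Small quantum multiplication by $c_1$ is an operator
\[
U=c_1\star=\sum_\beta q^{\omega(\beta)}U_\beta
\]
on $QH(X)=H^*(X,\Lambda)$, with $U_\beta\in\operatorname{End}H^*(X,\C)$.
Let $QH(X)_t$ be the sum of its generalized eigenspaces for the
eigenvalues of valuation $t$. Then $QH(X)=\bigoplus_tQH(X)_t$ as an
algebra. We say that $U$ \emph{converges} if
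$\sum\rho^{\omega(\beta)}\|U_\beta\|<\infty$ for some $\rho>0$. For a
Fano manifold the sum is finite. Convergence is conjectured in
general; see McLean \cite{mclean} for bounds on the invariants.

\begin{theorem}\label{last}
If $X$ is uniruled and $U$ converges, then $U$ has an eigenvalue of
valuation $\tau$. In particular this holds for every Fano manifold and
every ample class.
\end{theorem}

Theorem \ref{last} allows arbitrary singularities in the running. The
next result restricts the running but needs no convergence. An
\emph{elementary} transition is a blow-down with smooth center, or a
flip of smooth varieties given by a simple wall-crossing of git
quotients; see Definition \ref{elementary}.

\begin{theorem}\label{all}
Suppose that a running for $(X,\omega)$ begins with $k\ge0$ elementary
transitions $X=X_0\dashrightarrow\dots\dashrightarrow X_k$ at times
$t_1<\dots<t_k$. Let $t_{k+1}\in(t_k,\infty]$ be the time at which the
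class leaves the ample cone of $X_k$.
\begin{enumerate}
\item {\rm (Birational transitions)} For $t<t_{k+1}$ the summand
$QH(X)_t$ vanishes unless $t$ is one of $t_1,\dots,t_k$, and
\[
\dim QH(X)_{t_i}=\dim H^*(X_{i-1})-\dim H^*(X_i)>0 .
\]
\item {\rm (Mori fibration)} If the transition at $t_{k+1}$ is an
elementary Mori fibration, then $t_{k+1}=\tau$ and $QH(X)_\tau\neq0$.
\end{enumerate}
\end{theorem}

Thus if the whole running is elementary, the finite valuations
$t\le\tau$ are exactly the transition times, and the birational
transitions have the multiplicities predicted in \cite{cw}. This
covers every projective surface with a generic ample class.

The relation between eigenvalues and transition times was found for
toric varieties by Gonz\'alez-Woodward \cite{gw}. For a single
transition, decompositions of quantum cohomology are due to Bayer
\cite{bayer}, Iritani \cite{iritani}, Shen-Shoemaker \cite{ss} and
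Gu-Yu-Yu \cite{gyy}. Theorem \ref{all} is built on \cite{iritani} and
\cite{gyy}; what we add there is the control needed to iterate them,
and the final fibration. Symplectic invariance of extremal rays was
studied by Ruan \cite{ruan:rays} and Wi\'sniewski \cite{wis}. Quantum
periods along the threefold mmp are studied by He-Sheshmani-Yau
\cite{hsy}.

For Fano manifolds, the growth of the quantum period is compared with
the spectrum of $U$ by Galkin et al.\ \cite{ghikls}. To our knowledge,
in the Fano case lower bounds for point descendants by free curves,
and their use to produce non-zero eigenvalues, already occur in the
proof of the generalized Mukai conjecture \cite{mukai}, and we claim
no novelty for that mechanism. The new step in Theorem \ref{main} is
an area inequality that controls bubbles of non-positive Chern number.
The existence of a curve attaining the minimum depends on the recent
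theorem of Xu \cite{xu} on free curves in singular Fano varieties.

Our results fall short of the following general form of the
prediction, and we prove nothing about Fukaya categories.

\begin{conjecture}
For generic $\omega$, the finite valuations $t\le\tau$ of the
eigenvalues of $U$ are the transition times of the running, whatever
its singularities.
\end{conjecture}

\noindent What remains is to treat the birational transitions from the
first non-elementary one on, including those between orbifolds, and to
remove the convergence hypothesis from Theorem \ref{last}. The bound
$t\le\tau$ is needed, by Example \ref{products}.

The proof of Theorem \ref{main} combines a contraction of the moduli
space with a dimension count. On the space of stable maps through a
very general point, the class $\psi$ is pulled back from a weighted
projective space. The contraction remembers only the component through
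the point and the positions of the bubbles on it. A bubble contributes
a dimension to the image only if it can pass through a general point,
and then it has area at least $2\tau$. So the image has dimension at
most $\omega(\beta)/\tau-2$, and its boundary has strictly smaller
dimension than this. When $\omega(\beta)=\tau c_1(\beta)$ the virtual
class therefore pushes forward to the cycle of free curves. Theorem
\ref{last} follows from a Perron theorem for the recursion satisfied
by the descendants. Theorem \ref{all} is proved by induction on the
transitions. Its main difficulty is that each transition produces a
multiple of the unit, which shifts all later eigenvalues. We show that
this shift has valuation greater than $\tau$.

\chapter{Runnings of the minimal model program}

\section{Transition times}

\begin{definition}
A \emph{running} for $(X,\omega)$ is a sequence
$X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ of divisorial
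contractions and flips of $K$-negative extremal rays, with
\emph{transition times} $0<t_1\le t_2\le\cdots$, such that the
following holds. If $\omega^i$ is the push-forward of $\omega$ to
$X_i$, then $\omega^{i}+t_{i+1}K_{X_i}$ is nef and vanishes on the ray
that is contracted. A running may stop with a \emph{Mori fibration}
$X_k\to S$, the contraction of a ray of fiber type, at a time
$t_{k+1}$ subject to the same condition.
\end{definition}

If $\tau<\infty$, then a running that stops with a Mori fibration
exists by Birkar-Cascini-Hacon-McKernan \cite[Corollary 1.3.3]{bchm};
see also Araujo \cite{araujo}. For $t\ge t_i$ the $i$-th step is
non-positive for the class $\omega+tK$. So on a common resolution the
pull-back of $\omega+tK$ is that of $\omega^i+tK_{X_i}$ plus an
effective divisor. In particular $\omega+t_{i+1}K$ is
pseudo-effective, and $t_{i+1}\le\tau$.

\begin{definition}\label{elementary}
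A step of a running is \emph{elementary} if its source $X_i$ is
smooth, the class $\omega^i+t_{i+1}K_{X_i}$ is the pull-back of an
ample class under the extremal contraction, and the step is of one of
the following types.
\begin{enumerate}
\item {\rm (Blow-down)} $X_i$ is the blow-up of a smooth variety
$X_{i+1}$ along a smooth connected center.
\item {\rm (Flip)} $X_i\dashrightarrow X_{i+1}$ is a flip that is a
simple wall-crossing of git quotients in the sense of \cite{gyy}. It
is then a standard flip, and $X_{i+1}$ is smooth.
\item {\rm (Fibration)} The step is any Mori fibration.
\end{enumerate}
\end{definition}

\noindent After an elementary birational step, the class
$\omega^{i+1}+tK_{X_{i+1}}$ is ample for $t$ slightly larger than
$t_{i+1}$. The condition on the class holds for all $\omega$ outside
countably many hyperplanes.

\section{Free curves}

For a class $\gamma\ne0$ let $Y_\gamma\subset X$ be the image of the
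evaluation map on $\Mbar_{0,1}(X,\gamma)$. It is closed. Call $\gamma$
\emph{covering} if $Y_\gamma=X$. A very general point $x\in X$ has two
properties. Every non-constant map $\P^1\to X$ through $x$ is free
\cite[II.3.11]{kollar:book}, and $x\notin Y_\gamma$ for every
non-covering $\gamma$.

\begin{lemma}\label{area}
Let $\eta$ be a nef class on $X$, and suppose that $\eta+\delta K$ is
pseudo-effective, where $\delta>0$.
\begin{enumerate}
\item The class $\beta$ of a free curve satisfies
$\eta(\beta)\ge\delta c_1(\beta)\ge2\delta$.
\item A covering class $\gamma$ satisfies $\eta(\gamma)\ge2\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A free curve moves in a dominant family, so it has non-negative degree
on pseudo-effective classes. It has $c_1(\beta)\ge2$ because $f^*TX$
is globally generated and receives a non-zero map from $T\P^1$. A
stable map of covering class through a very general point has a free
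component, and $\eta$ is non-negative on the other components.
\end{proof}

In particular, if $\tau=\infty$ there are no free curves and no
covering classes, and all invariants with a point insertion and
$\beta\ne0$ vanish. Theorem \ref{main} is then trivial.

\begin{lemma}\label{attained}
If $\tau<\infty$, there is a free curve whose class satisfies
$\omega(\beta)=\tau c_1(\beta)$. Every running that stops with a Mori
fibration does so at time $\tau$.
\end{lemma}

\begin{proof}
We transport a curve from the Mori fiber back to $X$, as in Wu
\cite[Section 2.1]{wu}. Let $X_k\to S$ be the Mori fibration, at time
$t_{k+1}\le\tau$. Its general fiber $F$ is a klt Fano variety. By Xu
\cite[Theorem 1.1]{xu}, every klt Fano variety has a free curve in its
smooth locus. The smooth locus of $F$ lies in that of $X_k$, with
trivial normal bundle, so this curve is free in $X_k$.

The inverse map $X_k\dashrightarrow X$ is an open immersion outside a
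closed subset of codimension at least two. A general deformation of a
free curve avoids that subset \cite[II.3.7]{kollar:book}. It therefore
gives a free curve in $X$ with the same degrees against $\omega$ and
$K$. Its class satisfies $\omega(\beta)=t_{k+1}c_1(\beta)$, and Lemma
\ref{area} gives $t_{k+1}\ge\tau$.
\end{proof}

\chapter{Point descendants}

In this chapter $\tau<\infty$. Fix a very general point $x$, and an
embedding $X\subset\P^N$ with $x=[1:0:\dots:0]$. Let $\beta\neq0$ be
an effective class, of degree $d$ in $\P^N$. Let
\[
M=\ev^{-1}(x)\subset\Mbar_{0,1}(X,\beta),
\]
with its reduced structure. The refined Gysin map for $x\to X$ gives a
class $[M]^{\vir}$ of dimension $c_1(\beta)-2$, and
$G_\beta=\int_{[M]^{\vir}}\psi^{c_1(\beta)-2}$. Let $M^\circ\subset M$
be the open locus of maps with irreducible domain.

\section{A contraction of the moduli space}

The following construction is a quotient of Givental's map to the
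linear sigma model; compare Musta\c{t}\v{a}-Musta\c{t}\v{a} \cite{mm}.

Let $(C,p,f)\in M$. Call the component $C_0$ containing $p$ the
\emph{main component}. The line bundle $\cO_C(p)$ is generated by its
two sections. It defines a map $y:C\to\P^1$ with a pole at $p$, which
is an isomorphism on $C_0$ and contracts the other components. This
\emph{coordinate} $y$ is unique up to $y\mapsto\lambda y+\mu$. The
choices of coordinate form a torsor $\tilde M\to M$ under the affine
group.

The pair $(f,y)$ is an unmarked stable map to $\P^N\times\P^1$ of
bidegree $(d,1)$. By Givental \cite[Main Lemma]{givental}, see also
\cite[Lemma 2.6]{lly}, there is a morphism from the space of such maps
to the projective space of $(N+1)$-tuples of polynomials in $y$ of
degree at most $d$. It is described as follows. Write $f_0=f|_{C_0}$
as $[R_0:\dots:R_N]$ with coprime polynomials $R_i$. Suppose that
trees of degrees $d_1,\dots,d_l$ are attached to $C_0$ at
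$y=a_1,\dots,a_l$. Then the image is
\begin{equation}\label{tuple}
P_i(y)=R_i(y)\prod_{j=1}^l(y-a_j)^{d_j},\qquad i=0,\dots,N .
\end{equation}
Each $d_j$ is positive, by stability. Since $f_0(\infty)=x$, we may
normalize so that $P_0$ is monic of degree $d$, and then $\deg P_i<d$
for $i>0$. Let $\A$ be the affine space of such tuples. We obtain a
morphism $\tilde M\to\A$, equivariant for the affine group.

Let $\A_0\subset\A$ be the hyperplane on which the roots of $P_0$ sum
to zero. It is a slice for translations. Scaling of $y$ acts on it
linearly, with weight $j\in\{1,\dots,d\}$ on the coefficients of
$y^{d-j}$. The origin of $\A_0$ is the tuple $(y^d,0,\dots,0)$. Let
$\cP=[(\A_0-\{0\})/\C^\times]$ be the corresponding weighted
projective stack.

\begin{lemma}\label{contraction}
The map \eqref{tuple} induces a morphism $\phi:M\to\cP$ with
$\phi^*c_1(\cO(1))=\psi$.
\end{lemma}

\begin{proof}
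The tuple \eqref{tuple} equals $(y^d,0,\dots,0)$ only if $f_0$ is
constant and $l=1$. Stability excludes this. The preimage of $\A_0$ in
$\tilde M$ is a $\C^\times$-torsor over $M$, so $\phi$ is defined. The
differential of $1/y$ at $p$ trivializes the cotangent line
$\mathbb L$ on this torsor. Under $y\mapsto\lambda y$ the differential
is multiplied by $\lambda^{-1}$, and a coefficient of weight $j$ is
multiplied by $\lambda^j$. Such a coefficient therefore defines a
section of $\mathbb L^j$, and $\phi^*\cO(1)=\mathbb L$.
\end{proof}

\section{Dimension of the image}

\begin{proposition}\label{dimension}
We have
\[
\dim\phi(M)\le\frac{\omega(\beta)}{\tau}-2,\qquad
\dim\phi(M-M^\circ)<\frac{\omega(\beta)}{\tau}-2,
\]
whenever these sets are non-empty.
\end{proposition}

\begin{proof}
We bound the number of parameters in \eqref{tuple} by the area. The
stack $M$ is a finite union of strata, on each of which the class
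$\beta_0$ of $f_0$ and the classes $\gamma_1,\dots,\gamma_l$ of the
trees are constant. Fix a stratum, and let $l'$ be the number of
indices $j$ for which $\gamma_j$ is covering.

The tuple \eqref{tuple} is determined by $f_0$ and $a_1,\dots,a_l$.
The map $f_0$ is constant or free, because it sends $\infty$ to $x$.
Hence $H^1(f_0^*TX(-\infty))=0$, and $f_0$ varies in a space of
dimension $c_1(\beta_0)$. We have $f_0(a_j)\in Y_{\gamma_j}$. If
$\gamma_j$ is not covering then $x\notin Y_{\gamma_j}$, so
$f_0^{-1}(Y_{\gamma_j})$ is finite. For given $f_0$ there are then
only finitely many possibilities for $a_j$. So the image of the
stratum in $\A$ has dimension at most $c_1(\beta_0)+l'$. Its image in
$\cP$ has dimension at most $c_1(\beta_0)+l'-2$.

Now apply Lemma \ref{area} with $\eta=\omega$ and $\delta=\tau$. It
gives
\[
\omega(\beta)=\omega(\beta_0)+\sum_j\omega(\gamma_j)
\ \ge\ \tau c_1(\beta_0)+2\tau l'
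+\sum_{\gamma_j\text{ not covering}}\omega(\gamma_j).
\]
Thus $\tau(c_1(\beta_0)+l')\le\omega(\beta)$. The inequality is strict
if $l>0$, since then either $l'>0$ or the last sum is positive.
\end{proof}

\begin{corollary}\label{vanishing}
If $j\ge0$ and $\omega(\beta)<\tau(j+2)$, then $\psi^j=0$ in the
rational cohomology of $M$. If $j\ge1$ and $\omega(\beta)<\tau j$,
then $\langle\psi^{j-1}\pt,\alpha\rangle_{0,2,\beta}=0$ for all
$\alpha\in H^*(X)$.
\end{corollary}

\begin{proof}
The class $\psi^j$ is pulled back from $\phi(M)$, which is empty or
has dimension less than $j$. This proves the first claim. The second
invariant is an integral over $\pi^{-1}(M)$, where $\pi$ forgets the
second marking. If $j=1$ this space is empty, by the first claim. If
$j\ge2$, recall that $\psi_1=\pi^*\psi+D$, where $D$ is the divisor on
which the markings collide, and that $\psi_1\cdot D=0$. Hence
$\psi_1^{j-1}=\psi_1\cdot\pi^*\psi^{j-2}$, which vanishes by the first
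claim.
\end{proof}

\section{Positivity}

\begin{proposition}\label{positive}
Suppose that $\omega(\beta)=\tau c_1(\beta)$. If $\beta$ is the class
of a free curve, then $G_\beta\ge d^{-c_1(\beta)}$. Otherwise
$G_\beta=0$.
\end{proposition}

\begin{proof}
Put $m=c_1(\beta)-2$. By Proposition \ref{dimension} the image
$\phi(M)$ has dimension at most $m$, and $\phi(M-M^\circ)$ has smaller
dimension. So the $m$-cycle $\phi_*[M]^{\vir}$ is determined by its
restriction to the complement of $\phi(M-M^\circ)$.

At points of $M^\circ$ we have $H^1(f^*TX(-p))=0$. There the moduli
space is unobstructed and the evaluation map is smooth, so
$[M]^{\vir}$ restricts to the fundamental class of $M^\circ$. Over
$M^\circ$ the map $\tilde M\to\A$ is the inclusion of the space of
based maps $\P^1\to X$ among the coprime tuples. Its image is disjoint
from that of the reducible curves. Therefore
\[
\phi_*[M]^{\vir}=\sum_W[W],
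\]
where $W$ runs over the closures of the images of the components of
$M^\circ$. The sum is non-empty exactly when $\beta$ is the class of a
free curve. Indeed, the deformations of a free curve cover a dense
open set, and we may take the very general point $x$ inside it.

It remains to see that an integral closed substack $W\subset\cP$ of
dimension $m$ satisfies $\int_Wc_1(\cO(1))^m\ge d^{-m-1}$. If $m=0$,
then $W$ is a point whose stabilizer has order at most $d$. If $m>0$,
choose a coordinate that does not vanish identically on $W$. It has
some weight $j\le d$. Its divisor on $W$ is effective, is non-zero
because $\cO(1)$ is ample, and represents $j\,c_1(\cO(1))\cap[W]$. The
bound follows by induction on $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Corollary \ref{vanishing} with $j=c_1(\beta)-2$. Part (2)
is Proposition \ref{positive}. Part (3) follows from these and Lemma
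\ref{attained}.
\end{proof}

We will need the positivity in quantitative form. Let
\[
g_j=j!\sum_{c_1(\beta)=j,\ \omega(\beta)=\tau j}G_\beta .
\]

\begin{corollary}\label{growth}
There is a constant $c>0$ such that $g_j\ge c^{\,j}$ for infinitely
many $j$.
\end{corollary}

\begin{proof}
Take $\beta$ as in Lemma \ref{attained}, of degree $d$. Each multiple
$k\beta$ is the class of a free curve, obtained by composing with a
cover of $\P^1$. All terms of $g_j$ are non-negative. So for
$j=kc_1(\beta)$ we get
$g_j\ge (j/e)^j(kd)^{-j}=(c_1(\beta)/ed)^j$.
\end{proof}

Theorem \ref{main} also describes the cone that appears in Batyrev's
cone theorem for movable curves \cite{araujo}. Let $\NM(X)$ be the
cone dual to the pseudo-effective divisors.

\begin{corollary}
The cone $\NE(X)_{K\ge0}+\NM(X)$ is the closed convex cone generated
by $\NE(X)_{K\ge0}$ and the classes $\beta$ with $G_\beta\ne0$.
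\end{corollary}

\begin{proof}
Both cones are closed, lie in $\NE(X)$ and contain $\NE(X)_{K\ge0}$.
So their duals have non-empty interior, and their interior points have
the form $\omega+tK$ with $\omega$ ample and $t\ge0$. Such a class
lies in the first dual cone if and only if $t\le\tau(X,\omega)$. By
Theorem \ref{main}(3) the same is true for the second.
\end{proof}

\chapter{The last eigenvalue}

\section{A recursion}

Let $(\,,)$ be the Poincar\'e pairing. Define
$v_{j,\beta}\in H^{\rm even}(X,\C)$ by $v_{0,0}=\pt$ and
\[
(v_{j,\beta},\alpha)=\langle\psi^{j-1}\pt,\alpha\rangle_{0,2,\beta},
\qquad j\ge1,\ \beta\neq0,
\]
all other $v_{j,\beta}$ being zero. Let $\nu$ be the operator that
acts on $H^{2i}(X)$ by $n-i$. The following is the quantum
differential equation for the point class.

\begin{lemma}\label{recursion}
For all $j\ge0$ and all $\beta$,
\[
\sum_{\beta_1+\beta_2=\beta}U_{\beta_1}v_{j,\beta_2}=(j+1+\nu)\,v_{j+1,\beta}.
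\]
For $j\ge2$, the pairing $(v_{j,\beta},1)$ equals $G_\beta$ if
$c_1(\beta)=j$ and is zero otherwise.
\end{lemma}

\begin{proof}
We use the standard genus zero relations \cite[Chapter 10]{ck}. Pair
the left side with $\alpha\in H^{2i}(X)$. The result is
$\langle\psi^j\pt,c_1,\alpha\rangle_{0,3,\beta}$, by definition if
$j=0$ and by the topological recursion relation if $j\geq1$. Since
$c_1\cup\pt=0$, this vanishes for $\beta=0$. For $\beta\ne0$ the
divisor equation turns it into $c_1(\beta)(v_{j+1,\beta},\alpha)$. For
dimension reasons the last pairing vanishes unless $c_1(\beta)=j+1+i$.
This proves the recursion. The second statement is the string
equation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{invariance}]
The three-point invariants of a projective variety agree with the
symplectic ones \cite{siebert}, and these depend only on the
deformation class of the symplectic form. The operator $j+1+\nu$ is
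invertible, so by Lemma \ref{recursion} the three-point invariants
determine every $G_\beta$. Hence $G_\beta(X)=G_{\varphi_*\beta}(X')$.
Now apply parts (2) and (3) of Theorem \ref{main}.
\end{proof}

Put $w_j=j!\sum_\beta q^{\omega(\beta)}v_{j,\beta}$. Then $w_0=\pt$
and
\begin{equation}\label{wrec}
w_{j+1}=\Bigl(1+\frac{\nu}{j+1}\Bigr)^{-1}Uw_j .
\end{equation}
If $\tau<\infty$, then Corollary \ref{vanishing} and Lemma
\ref{recursion} give
\begin{equation}\label{wval}
\val(w_j)\ge\tau j,\qquad (w_j,1)=g_j\,q^{\tau j}+\text{higher order}\quad(j\geq 2).
\end{equation}

\section{Growth rates}

We use a version of Perron's theorem on difference equations, cf.\
Pituk \cite{pituk}.

\begin{lemma}\label{perron}
Let $U$ and $B_j$ be bounded operators on a complex Banach space, with
$\|B_j\|\to0$. Suppose that $w_{j+1}=(U+B_j)w_j$, and that
$r=\limsup\|w_j\|^{1/j}$ is positive. Then the spectrum of $U$
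contains a point of modulus $r$.
\end{lemma}

\begin{proof}
Suppose not. Then the spectrum avoids an annulus
$r-\epsilon\le|\lambda|\le r+\epsilon$ with $0<\epsilon<r$. Split the
space into the inner and outer spectral subspaces, and write
$u=u^-+u^+$ accordingly. Choose an equivalent norm with
\[
\|u\|=\max(\|u^-\|,\|u^+\|),\qquad
\|Uu^-\|\le(r-\epsilon)\|u^-\|,\qquad
\|Uu^+\|\ge(r+\epsilon)\|u^+\|.
\]
Consider only $j$ so large that $\|B_j\|\le\epsilon/2$. No $w_j$ is
zero, since $r>0$. If $\|w_j^+\|\ge\|w_j^-\|$ for some $j$, then
\[
\|w_{j+1}^+\|\ge(r+\epsilon/2)\|w_j\|\ge\|w_{j+1}^-\|.
\]
The inequality then persists, and the growth rate is at least
$r+\epsilon/2$. Otherwise $\|w_j\|=\|w_j^-\|$ for all large $j$, and
the growth rate is at most $r-\epsilon/2$. Both cases contradict the
definition of $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{last}]
We compare the growth of $w_j$ with the spectrum of $U$ over a Banach
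algebra of series. For $0<\rho<1$ let $\mathcal A_\rho$ be the algebra
of sums $\sum_{e\in\R}a_eq^e$ with finite norm
$\|a\|_\rho=\sum|a_e|\rho^e$. Choose $\rho_0$ so that the entries of
$U$ lie in $\mathcal A_{\rho_0}$. If
$a\in\Lambda\cap\mathcal A_{\rho_0}$ and $\rho\le\rho_0$, then
\begin{equation}\label{schwarz}
\|a\|_\rho\le(\rho/\rho_0)^{\val(a)}\|a\|_{\rho_0}.
\end{equation}

By \eqref{wrec} the norms $\|w_j\|_{\rho_0}$ grow at most
exponentially. Combine this with \eqref{wval}, \eqref{schwarz} and
Corollary \ref{growth}. We obtain constants $c,C>0$, independent of
$\rho\le\rho_0$, such that
\[
c\rho^\tau\le\limsup_j\|w_j\|_\rho^{1/j}\le C\rho^\tau .
\]
Apply Lemma \ref{perron} to the space
$H^{\rm even}(X)\otimes\mathcal A_\rho$. It gives a complex number
$\lambda$ with $c\rho^\tau\le|\lambda|\le C\rho^\tau$ for which
$\lambda-U$ is not invertible.

Let $\chi(\lambda)=\sum\chi_i\lambda^i$ be the characteristic
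polynomial of $U$ on even cohomology, and suppose that it has no root
of valuation $\tau$. By the theory of Newton polygons, the minimum of
$\val(\chi_i)+i\tau$ is attained at a single index $i_0$. Let $aq^e$
be the leading term of $\chi_{i_0}$. By \eqref{schwarz},
\[
\|\chi(\lambda)-aq^e\lambda^{i_0}\|_\rho=o(\rho^{\,e+i_0\tau})
\qquad\text{as }\rho\to0,
\]
uniformly for $c\rho^\tau\le|\lambda|\le C\rho^\tau$. The monomial
$aq^e\lambda^{i_0}$ is invertible in $\mathcal A_\rho$, and its
inverse has norm $O(\rho^{-e-i_0\tau})$. So for small $\rho$ the
element $\chi(\lambda)$ is invertible for all such $\lambda$, and
hence so is $\lambda-U$. This is a contradiction.
\end{proof}

For a Mori fibration with smooth total space, the same argument
applies to the fiber classes alone.

\begin{proposition}\label{fibration}
Let $V\to S$ be a Mori fibration with $V$ smooth and projective, and
let $R$ be its extremal ray. Then the operator
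$U^R=\sum_{\beta\in R}U_\beta$ on $H^*(V,\C)$, including the term
$\beta=0$, is not nilpotent.
\end{proposition}

\begin{proof}
The sum is finite, because $c_1$ is positive on $R-\{0\}$. Let $\eta$
be the pull-back of an ample class on $S$. For small $\epsilon>0$ the
class $\omega=\eta-\epsilon K_V$ is ample. Its extinction time is
$\epsilon$, since $\eta$ is nef and vanishes on the curves in the
fibers, which cover $V$. The effective classes with
$\omega(\beta)=\epsilon c_1(\beta)$ are those in $R$.

Put $\bar w_j=j!\sum_{\beta\in R}v_{j,\beta}$. Since $R$ is extremal,
Lemma \ref{recursion} shows that these vectors satisfy \eqref{wrec}
with $U^R$ in place of $U$. We have $(\bar w_j,1)=g_j$ for $j\ge2$. So
their growth rate is positive by Corollary \ref{growth}, and Lemma
\ref{perron} gives a non-zero eigenvalue.
\end{proof}

\chapter{Crossing the walls}

\section{Bulk deformations}

Each transition replaces the small quantum product by a bulk-deformed
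product on the next model. We first set up these deformations.

\begin{definition}
Let $V$ be a smooth projective variety. A \emph{parameter} on $V$ is a
pair $(\eta,b)$ with $\eta\in N^1(V)$ and $b=\sum_{j\ge0}b_j$, where
$b_j\in H^{2j}(V,\Lambda)$.
\begin{enumerate}
\item {\rm (Boundedness)} The parameter is \emph{bounded at time $t$}
if $\val(b_j)\ge(1-j)t$ for all $j\ge1$. It is then bounded at all
later times.
\item {\rm (Admissibility)} The parameter is \emph{admissible} if it
is bounded at some time $t$ for which $\eta+tK_V$ is ample.
\item {\rm (Rescaling)} The \emph{rescaling by $t$} is the parameter
$(\eta+tK_V,\sum_jq^{(j-1)t}b_j)$.
\end{enumerate}
\end{definition}

For an admissible parameter, the big quantum product at the point $b$,
with Novikov variables $q^{\eta(\beta)}$, is defined over $\Lambda$.
Indeed, $b_0$ does not enter the product, and $b_1$ enters through the
factor $e^{b_1(\beta)}$, which has valuation zero. The other
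insertions $b_{j_1},\dots,b_{j_m}$ satisfy
$\sum(j_i-1)=c_1(\beta)+O(1)$ for dimension reasons. So each $\beta$
contributes finitely many terms, of valuation at least
$(\eta+tK_V)(\beta)-O(1)$. Let $E_{\eta,b}$ be the operator of
multiplication by the Euler field $c_1+\sum_j(1-j)b_j$. Thus
$U=E_{\omega,0}$.

\begin{lemma}\label{scaling}
Let $(\eta,b)$ be admissible.
\begin{enumerate}
\item The operator $E_{\eta,b}$ is conjugate to $q^t$ times the
corresponding operator for the rescaling by $t$.
\item Suppose that $(\eta,b)$ is bounded at a time $s<t$, that
$\eta+tK_V$ is ample, and that $\val(b_0)>t$. Then every eigenvalue of
$E_{\eta,b}$ has valuation greater than $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the dimension constraint, multiplication by $q^{ti/2}$ on $H^i(V)$
is an isomorphism from the original product to the rescaled one. It
sends the Euler field to $q^t$ times the rescaled Euler field. This
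proves (1). In (2) the rescaled class is ample, and the rescaled $b_j$
have positive valuation for $j\ne1$. So the rescaled operator has
entries of non-negative valuation, and modulo positive valuation it is
the nilpotent operator $c_1\cup$.
\end{proof}

\section{Decomposition theorems}

Let $V\dashrightarrow V'$ be an elementary blow-down or flip, and let
$V\to Y$ be the extremal contraction. There is a birational morphism
$V'\to Y$, which is the identity for a blow-down. Let $a$ be the class
of a line in a contracted fiber, and put $r=c_1(a)>0$. Let $A$ be the
pull-back to $V$ of an ample class on $Y$. Write $\xi\mapsto\xi'$ for
the push-forward $N^1(V)\to N^1(V')$. We use its transpose to regard
curve classes on $V'$ as curve classes on $V$.

Let $\bb=\sum_{j\ge2}\bb_j$ be a formal point of
$\bigoplus_{j\ge2}H^{2j}(V)$. Consider the monomials $Q^\beta\bb^I$,
where $\beta\in\NE(V)+\R a$ and $2r\beta$ is integral. We use complex
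degrees: $Q^\beta$ has degree $c_1(\beta)$, the coordinates of $\bb_j$
have degree $1-j$, and a further variable $z$ has degree one. Let
$\cR$ be the graded ring spanned by these monomials, completed in each
degree with respect to $A(\beta)+|I|$. Since $Q^a$ has non-zero
degree, a homogeneous element has only finitely many terms with
$A(\beta)+|I|$ below a given bound. Let $\mathfrak m\subset\cR$ be the
ideal spanned by the monomials with $A(\beta)+|I|>0$.

The \emph{quantum $D$-module} $H^*(V)\otimes\cR[[z]]$, completed in
the graded sense, carries the operators
\[
D_\xi=z\partial_\xi+\xi\star_\bb,\qquad
D_z=z^2\partial_z+z\mu-E\star_\bb .
\]
Here $\xi\in N^1(V)$ and $\partial_\xi Q^\beta=\xi(\beta)Q^\beta$,
while $\mu$ is the grading operator and $E$ is the Euler field. Given
a homogeneous element $\bb'\in H^{\rm even}(V')\otimes\cR$ of degree
one, the pulled-back quantum $D$-module $H^*(V')\otimes\cR[[z]]$
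carries the operators
\[
D'_\xi=z\partial_\xi+(\xi'+\partial_\xi\bb')\star_{\bb'},\qquad
D'_z=z^2\partial_z+z\mu'-E'\star_{\bb'} .
\]
We use the following part of the decomposition theorems of Iritani
\cite[Theorems 1.1 and 5.18]{iritani} for blow-downs and of Gu-Yu-Yu
\cite[Theorem 1.2 and Remark 1.5]{gyy} for flips, restricted to our
bulk parameters.

\begin{theorem}\label{decomposition}
There exist $\bb'$ as above and a homogeneous, split surjective,
$\cR[[z]]$-linear map
\[
\Pi:H^*(V)\otimes\cR[[z]]\to H^*(V')\otimes\cR[[z]]
\]
with $\Pi D_\xi=D'_\xi\Pi$ and $\Pi D_z=D'_z\Pi$. Its kernel is free
of rank $\dim H^*(V)-\dim H^*(V')>0$. Modulo $z$ and $\mathfrak m$,
the eigenvalues of $E\star$ on the kernel are non-zero multiples of
$Q^{a/r}$.
\end{theorem}

\noindent The kernel is a sum of copies of the quantum $D$-module of
the center of the transition. Setting $z=0$ in the relation for $D_z$
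shows that $\Pi|_{z=0}$ intertwines $E\star$ and $E'\star$.

\section{The unit term}

The component $\bb'_0\in H^0(V')\otimes\cR$ is added to every
eigenvalue that survives the transition. Homogeneity alone does not
prevent it from overwhelming the eigenvalues of the later transitions.
We control it by following the point class.

\begin{proposition}\label{unit}
Let $\eta$ be the pull-back to $V$ of an ample class on $Y$. If
$\eta+\delta K_V$ is pseudo-effective, where $\delta>0$, then every
monomial $Q^\beta\bb^I$ that occurs in $\bb'_0$ satisfies
$\eta(\beta)\ge2\delta$.
\end{proposition}

\begin{proof}
Work modulo the ideal spanned by the monomials with
$\eta(\beta)\ge2\delta$. This ideal is preserved by $\partial_A$. The
classes $\eta$ and $\eta'$ are nef, and $\eta'+\delta K_{V'}$ is
pseudo-effective. So by Lemma \ref{area} the ideal contains $Q^\beta$
for every covering class of $V$ or of $V'$. An invariant with a point
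insertion vanishes in every other non-zero class. Hence on both
varieties, quantum multiplication of any class with the point class is
the cup product. Writing $\pt'$ for the point class of $V'$, we get
\begin{equation}\label{ptrel}
\begin{gathered}
D_A\pt=0,\qquad E\star\pt=0,\\
D'_A(u\,\pt')=(z\partial_Au+u\,\partial_A\bb'_0)\,\pt',\qquad
E'\star\pt'=\bb'_0\,\pt',
\end{gathered}
\end{equation}
for any scalar $u$.

We claim that $\Pi(\pt)=u\,\pt'$ with $u$ a unit. Decompose
$\Pi(\pt)=\sum_{e\ge0}p_e$ according to the value $e=A(\beta)$. First
work modulo the terms with $A(\beta)>0$. By the divisor equation,
$D_A$ and $D'_A$ are then the cup products with $A$ and $A'$. The
classes $A^n$ and $(A')^n$ are non-zero multiples of $\pt$ and $\pt'$,
because $V$ and $V'$ are birational to $Y$. So $\Pi$ maps the image of
$D_A^n$, which is the span of $\pt$, into the span of $\pt'$. It maps
onto that span, because $\Pi$ is surjective. Hence $p_0=u_0\pt'$ with
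$u_0$ a unit.

Now let $e>0$, and suppose that $p_{e'}$ is a multiple of $\pt'$ for
all $e'<e$. We have $D'_A\Pi(\pt)=\Pi D_A\pt=0$. Take the part of this
equation with $A(\beta)=e$. By \eqref{ptrel} it says that
$zep_e+A'\cup p_e$ is a multiple of $\pt'$. The component of $p_e$ of
lowest cohomological degree is therefore annihilated by $ze$, unless
it lies in the top degree. So $p_e$ is a multiple of $\pt'$. The
values of $e$ are discrete, so this proves the claim, with
$u=u_0+\cdots$ a unit by completeness.

Finally, set $z=0$ and apply $\Pi$ to the relation $E\star\pt=0$. By
\eqref{ptrel} this gives $\bb'_0\,u|_{z=0}=0$. Hence $\bb'_0=0$ in the
quotient ring.
\end{proof}

\section{Iterating the transitions}

\begin{proof}[Proof of Theorem \ref{all}]
Put $t_0=0$ and $m_l=\dim H^*(X_{l-1})-\dim H^*(X_l)$. The class
$\omega^i+tK_{X_i}$ is ample for $t_i<t<t_{i+1}$, and
$t_k<t_{k+1}\le\tau$. We construct by induction on $i\le k$ a
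parameter $(\omega^i,b^i)$ on $X_i$ with the following properties.
\begin{enumerate}
\item[(a)] It is bounded at time $t_i$, and hence admissible.
\item[(b)] $\val(b^i_0)\ge2\tau-t_i$. If $\tau=\infty$ this means that
$b_0^i=0$.
\item[(c)] The eigenvalues of $U$, with multiplicity, are those of
$E_{\omega^i,b^i}$ together with $m_l$ eigenvalues of valuation $t_l$
for each $l=1,\dots,i$.
\end{enumerate}
For $i=0$ take $b^0=0$.

\smallskip\noindent\emph{Step 1: Specialize the decomposition.}
Suppose that $b^i$ is given and $i<k$. Put $V=X_i$, $V'=X_{i+1}$ and
$s=t_{i+1}$. Let $(\eta,b)$ be the rescaling of $(\omega^i,b^i)$ by
$s$. Then $\eta$ is the pull-back of an ample class on $Y$. We have
$\val(b_1)\ge0$, and $\val(b_j)>0$ for $j\ne1$. Consider the
substitution
\[
Q^\beta\mapsto e^{b_1(\beta)}q^{\eta(\beta)},\qquad
\bb\mapsto\sum_{j\ge2}b_j .
\]
The classes $\eta$ and $A$ are comparable on $\NE(V)+\R a$. So the
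substitution converges on every homogeneous element of $\cR$, to a
series of non-negative valuation. It sends $\mathfrak m$ to series of
positive valuation, and $Q^{a/r}$ to a series of valuation zero. It
sends $E\star$ to $E_{\eta,b}-b_0$.

By Theorem \ref{decomposition}, the operator $E_{\eta,b}$ has an
invariant subspace of dimension $m_{i+1}$, the specialization of the
kernel of $\Pi$, on which all eigenvalues have valuation zero. On the
quotient it acts as $E_{\eta',b'}$. Here $b'$ is the specialization of
$\bb'$, plus $b_0$, plus a class of degree two with the same periods
as $b_1$ on the curves of $V'$. All components of $b'$ have
non-negative valuation, so $(\eta',b')$ is bounded at time zero.

\smallskip\noindent\emph{Step 2: Rescale back.}
Define $(\omega^{i+1},b^{i+1})$ to be the rescaling of $(\eta',b')$ by
$-s$. It is bounded at time $s$, which is (a). Property (c) follows
from Step 1 and Lemma \ref{scaling}(1). For (b), note that
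$\eta+\delta K_V$ is pseudo-effective for every finite $\delta$ with
$0<\delta\le\tau-s$, being the push-forward of $\omega+(s+\delta)K$.
By Proposition \ref{unit}, the specialization of $\bb_0'$ has
valuation at least $2(\tau-s)$. Hence
\[
\val(b_0^{i+1}-b_0^i)\ge s+2(\tau-s)=2\tau-t_{i+1}.
\]
This completes the induction.

\smallskip\noindent\emph{Step 3: The last model.}
By (b) we have $\val(b^k_0)>t$ for every finite $t\le\tau$. Apply
Lemma \ref{scaling}(2) for all $t\in(t_k,t_{k+1})$. It shows that the
eigenvalues of $E_{\omega^k,b^k}$ have valuation at least $t_{k+1}$.
Together with (c) this proves part (1).

Suppose now that $X_k\to S$ is an elementary Mori fibration with ray
$R$. Then $t_{k+1}=\tau$ by Lemma \ref{attained}. Let $(\eta,b)$ be
the rescaling of $(\omega^k,b^k)$ by $\tau$. The class $\eta$ is nef
and vanishes exactly on $R$, and $\val(b_j)>0$ for $j\neq1$. Let $h$
be the constant term of $b_1$. Modulo positive valuation,
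$E_{\eta,b}$ is the operator $\sum_{\beta\in R}e^{h(\beta)}U_\beta$.
On the ray $R$ we have $e^{h(\beta)}=\zeta^{c_1(\beta)}$ for some
$\zeta\in\C^\times$. By homogeneity this operator is conjugate to
$\zeta U^R$, which is not nilpotent by Proposition \ref{fibration}. So
$E_{\eta,b}$ has an eigenvalue of valuation zero. By Lemma
\ref{scaling}(1) and (c), $U$ has an eigenvalue of valuation $\tau$.
\end{proof}

\section{Examples}

\begin{example}{\rm (Surfaces)}
Every birational step in a running for a smooth surface is the
blow-down of a $(-1)$-curve. For $\omega$ outside countably many
hyperplanes, all steps are elementary. By Theorem \ref{all}, each
blow-down contributes exactly one eigenvalue, whose valuation is the
time of the blow-down. If the surface is not uniruled, all other
eigenvalues vanish. If it is uniruled, the least valuation of the
other eigenvalues is $\tau$.
\end{example}

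\begin{example}\label{hirz}{\rm (Non-movable classes)}
Let $X$ be the Hirzebruch surface $\mathbb F_3$, with negative section
$\Gamma$ and fiber $F$. Here $\tau=\omega(F)/2$. The surface deforms
to the blow-up of $\P^2$ at a point, and $\beta=\Gamma+2F$ becomes the
class of a general line. So $G_\beta=1$, although $\beta\cdot\Gamma=-1$
and $\beta$ is not movable. In agreement with Theorem \ref{main}, we
have $\omega(\beta)>3\tau=\tau c_1(\beta)$ for every ample class on
$X$.
\end{example}

\begin{example}{\rm (A running through a non-quotient singularity)}
Let $B$ be a smooth cubic threefold with hyperplane class $L$, and let
$X=\P(\cO\oplus\cO(1))\to B$. Let $D$ be the negative section and
$\xi=D+L$. Then $c_1=2\xi+L$ is ample. The nef cone is spanned by
$\xi$ and $L$, and the pseudo-effective cone by $D$ and $L$. Take
$\omega=\alpha\xi+\gamma L$ with $0<\gamma<\alpha/2$. At time $\gamma$
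the running contracts $D$ to the vertex of the projective cone over
$B$, which is not a quotient singularity. The cone collapses to a
point at time $\tau=(\alpha+\gamma)/3$. Theorem \ref{last} gives an
eigenvalue of this valuation.
\end{example}

\begin{example}\label{products}{\rm (After the extinction time)}
For $\P^1\times\P^1$ with areas $\alpha<\gamma$, the eigenvalues are
$\pm2q^{\alpha/2}\pm2q^{\gamma/2}$. All have valuation
$\tau=\alpha/2$. So the time $\gamma/2$, at which the base of the Mori
fibration collapses, is not a valuation. On the other hand, $U$ has
the eigenvalue zero on the quadric threefold. For the product of the
quadric with a sphere of large area $\gamma$, the valuation
$\gamma/2>\tau$ therefore does occur.
\end{example}

\begin{thebibliography}{99}

\bibitem{araujo} C.~Araujo. The cone of pseudo-effective divisors of
log varieties after Batyrev. \emph{Math. Z.} 264:179--193, 2010.

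\bibitem{bayer} A.~Bayer. Semisimple quantum cohomology and blowups.
\emph{Int. Math. Res. Not.} (40):2069--2083, 2004.

\bibitem{bchm} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan.
Existence of minimal models for varieties of log general type.
\emph{J. Amer. Math. Soc.} 23:405--468, 2010.

\bibitem{bdpp} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, and
T.~Peternell. The pseudo-effective cone of a compact K\"ahler manifold
and varieties of negative Kodaira dimension. \emph{J. Algebraic Geom.}
22:201--248, 2013.

\bibitem{cw} F.~Charest and C.~Woodward. Floer cohomology and flips.
arXiv:1508.01573.

\bibitem{ck} D.~Cox and S.~Katz. \emph{Mirror symmetry and algebraic
geometry}. Amer. Math. Soc., 1999.

\bibitem{ghikls} S.~Galkin, J.~Hu, H.~Iritani, H.-Z.~Ke, C.~Li, and
Z.~Su. Revisiting Gamma conjecture I: counterexamples and
modifications. arXiv:2405.16979.

\bibitem{givental} A.~Givental. Equivariant Gromov-Witten invariants.
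\emph{Int. Math. Res. Not.} (13):613--663, 1996.

\bibitem{gw} E.~Gonz\'alez and C.~Woodward. Quantum cohomology and
toric minimal model programs. arXiv:1207.3253.

\bibitem{gyy} Z.~Gu, S.~Yu, and T.~Y.~Yu. Quantum cohomology of
variations of GIT quotients and flips. arXiv:2508.15770.

\bibitem{hsy} Y.~He, A.~Sheshmani, and S.-T.~Yau. Quantum periods and
threefold flips. arXiv:2611.19506.

\bibitem{iritani} H.~Iritani. Quantum cohomology of blowups.
arXiv:2307.13555.

\bibitem{kollar:book} J.~Koll\'ar. \emph{Rational curves on algebraic
varieties}. Springer, 1996.

\bibitem{kollar:low} J.~Koll\'ar. Low degree polynomial equations:
arithmetic, geometry and topology. In \emph{European Congress of
Mathematics, Vol.~I (Budapest, 1996)}. Birkh\"auser, 1998.

\bibitem{lly} B.~Lian, K.~Liu, and S.-T.~Yau. Mirror principle I.
\emph{Asian J. Math.} 1:729--763, 1997.

\bibitem{mclean} M.~McLean. Bounds for genus zero Gromov-Witten
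invariants. arXiv:2606.16997.

\bibitem{mm} A.~Musta\c{t}\v{a} and M.~A.~Musta\c{t}\v{a}.
Intermediate moduli spaces of stable maps. \emph{Invent. Math.}
167:47--90, 2007.

\bibitem{mukai} OpenAI. The generalized Mukai conjecture. Preprint,
September 2026, github.com/openai/math.

\bibitem{pituk} M.~Pituk. More on Poincar\'e's and Perron's theorems
for difference equations. \emph{J. Difference Equ. Appl.} 8:201--216,
2002.

\bibitem{ruan:rays} Y.~Ruan. Symplectic topology and extremal rays.
\emph{Geom. Funct. Anal.} 3:395--430, 1993.

\bibitem{ruan:vir} Y.~Ruan. Virtual neighborhoods and
pseudo-holomorphic curves. \emph{Turkish J. Math.} 23:161--231, 1999.

\bibitem{ss} Y.~Shen and M.~Shoemaker. Quantum spectrum and Gamma
structure for standard flips. Preprint, 2025.

\bibitem{siebert} B.~Siebert. Algebraic and symplectic Gromov-Witten
invariants coincide. \emph{Ann. Inst. Fourier} 49:1743--1795, 1999.

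\bibitem{wis} J.~Wi\'sniewski. Cohomological invariants of complex
manifolds coming from extremal rays. arXiv:math/9803010.

\bibitem{wu} J.~Wu. The exact nef-curve cone formula for dlt pairs.
arXiv:2611.34041.

\bibitem{xu} Z.~Xu. Free rational curves on singular Fano varieties.
arXiv:2611.30137.

\end{thebibliography}
\end{document}
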